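# On the weight part of Serre's Conjecture for Siegel modular forms of irregular weight

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an analogue for $\mathrm{GSp}_4$ of the theorem of Gross, Coleman–Voloch and Edixhoven on mod $p$ modular forms of weight one. Let $\bar\rho$ be the Galois representation of an ordinary Siegel eigenform of genus two whose weight is congruent to $(k,2)$ modulo $p-1$, where $2\le k\le p-1$. Under explicit genericity hypotheses, we show that $\bar\rho$ arises from an ordinary Katz form of weight $(k,2)$ and the same level if and only if its restriction to a decomposition group at $p$ contains an unramified plane. The case $k=2$ is the weight of abelian surfaces. The existence statement holds over every finite local coefficient ring, and so also gives a classicality theorem for $p$-adic eigenforms.

## 1. Introduction

### 1.1. Background and motivation

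The weight that Serre [Se] attaches to an odd irreducible representation $\bar\rho:G_{\mathbb Q}\to\mathrm{GL}_2(\overline{\mathbb F}_p)$ is always at least two. He asked what happens if Katz's forms of weight one are admitted, and whether his conjecture has counterparts for other fields and other reductive groups. The first question has a clean answer: for odd $p$, a modular $\bar\rho$ comes from weight one exactly when it is unramified at $p$ [Ed]. The existence of the form rests on the companion form theorem of Gross [Gr] and Coleman–Voloch [CV]. The form need not lift to characteristic zero.

Diamond and Sasaki [DS1, DS2] have proposed an extension to totally real fields, according to which the weights of the geometric eigenforms giving rise to $\bar\rho$, irregular weights included, can be read from $\bar\rho$ at $p$. They point out that this version of the weight problem has been studied much less than the cohomological one. Here we take it up for a group of higher rank.

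For $\mathrm{GSp}_4$, the role of weight one is played by the weights $(k,2)$. Companion forms in regular weight were predicted by Herzig–Tilouine [HT] and constructed by Gee–Geraghty [GG]. In weight $(k,2)$, the doubling arguments of Calegari–Geraghty [CG] and Boxer–Calegari–Gee–Pilloni [BCGP1] lead from ordinary forms to an unramified plane in the Galois representation. (See [So] for recent congruences from irregular to regular weight for Picard modular forms.) The lifting theorems of [CG, BCGP1] assume residual modularity in irregular weight. Deducing this from modularity in regular weight is identified as an open problem in [BCGP2, §1.2]. It is bypassed there by a classicality theorem in characteristic zero, based on the work of Pan [Pa].

The obstacle is the following. For $\mathrm{GL}_2$, two ordinary eigenforms with the same eigenvalues away from $p$ have the same Fourier coefficients of index prime to $p$, and the form of weight one is a linear combination of them, as in [BT]. The Fourier coefficients of a Siegel eigenform are not determined by its eigenvalues. So it is not enough to know that a second eigenform exists.

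The purpose of this paper is to solve the problem for ordinary representations, under the genericity condition of [CG]. We construct the second eigenform from the first, together with a relation between their Fourier coefficients. To do so we attach an étale cohomology class to the first form, translate it by a Weyl element, and restrict it to the perfectoid Igusa variety. The result solves an explicit Artin–Schreier equation. When the Galois representation has an unramified plane, the wild ramification of this equation forces the second form to exist.

We do not treat non-ordinary representations or the prime $2$.

### 1.2. Outline of the paper

Let $p$ be odd and $2\le k\le p-1$. Section 2 recalls what we need about $p$-adic Siegel forms. Let $f$ be an ordinary $p$-adic cuspidal eigenform of weight $(k,2)$ and tame level $K$ over a finite local ring $\Lambda$. Write $\alpha$, $\alpha\beta$ and $z$ for its eigenvalues under the Siegel operator $U_1$, the Klingen operator $U_2$ and the central element $p$. Its residual representation $\bar\rho$ is upper triangular on $G_p=G_{\mathbb Q_p}$, with diagonal

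$$\mathrm{ur}(\bar z/\bar\alpha),\quad \mathrm{ur}(\bar z/\bar\beta),\quad \chi^{1-k}\mathrm{ur}(\bar\beta),\quad \chi^{1-k}\mathrm{ur}(\bar\alpha).\tag{1}$$

We use three conditions. In the last, $\rho_f$ is the Galois representation of $f$ over $\Lambda$.

- **(I)** $\bar\rho\otimes\overline{\mathbb F}_p$ is irreducible and is not induced from a proper subgroup, and $\bar\alpha\ne\bar\beta$.
- **(II)** If $k=2$, then $(\bar\alpha^2-\bar z)(\bar\beta^2-\bar z)(\bar\alpha^2\bar\beta^2-\bar z^2)\neq0$.
- **(U)** There is an exact sequence $0\to W_0\to\rho_f|_{G_p}\to\chi^{1-k}\otimes W_1\to0$, with $W_0$ and $W_1$ unramified and free of rank two.

In Section 3 we study the effect of Hecke operators on poles along the non-ordinary locus, using Jacobi forms. In Section 4 we extend the vanishing theorem of Caraiani–Gulotta–Johansson [CGJ] from unipotent level to Borel level, and use it to realize $f$ in étale cohomology.

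Section 5 contains the main construction. It is suggested by the Kirillov models of Colmez [Co], Colmez–Wang [CW] and Howe [Ho] for $\mathrm{GL}_2$.

**Theorem 1.** *Assume (I) and (U). There is a unique ordinary $p$-adic eigenform $f'$ of weight $(k,2)$ and level $K$ with the following properties:*

- *it has the same eigenvalues as $f$ away from $p$ and for $U_2$, and $U_1f'=\beta f'$;*
- *its Fourier coefficients agree with those of $f$ at all exponents $[m,r,n]$ with $p\nmid n$ and with $m,r$ sufficiently divisible by $p$.*

In Section 6 we show that $\alpha f-\beta f'$ comes from a classical form of level prime to $p$.

**Theorem 2.** *Assume (I), (II) and (U). There is a Katz cuspidal eigenform $v$ of weight $(k,2)$ and level $K$ over $\Lambda$, with $\Lambda v\cong\Lambda$, having the same eigenvalues as $f$ away from $p$. The same holds if $\Lambda$ is the ring of integers of a finite extension of $\mathbb Q_p$.*

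In characteristic zero, (U) says that $\rho_f$ is de Rham. Unlike the classicality theorem of [BCGP2], Theorem 2 requires no multiplicity one statement, although it does require (I) and (II). Over a finite field we obtain the analogue of Edixhoven's theorem.

**Theorem 3.** *Let $\bar\rho$ arise from an ordinary cuspidal eigenform of level $K$ and of weight congruent to $(k,2)$ modulo $p-1$, for instance the regular weight $(k+p-1,p+1)$. Assume (I) and (II). Then $\bar\rho$ arises from an ordinary Katz cuspidal eigenform of weight $(k,2)$ and level $K$ if and only if $\bar\rho|_{G_p}$ has a two-dimensional unramified subrepresentation.*

The proofs use neither modularity lifting theorems nor Arthur's classification.

### 1.3. Notation and conventions

Let $\mathcal O$ be the ring of integers of a sufficiently large finite extension of $\mathbb Q_p$, with residue field $E$. Let $\Lambda$ be a local $\mathcal O$-algebra of finite cardinality with residue field $E$. We write $\chi$ for the cyclotomic character, $I_p\subset G_p$ for inertia, and $\mathrm{ur}(x)$ for the unramified character sending arithmetic Frobenius to $x$.

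Put $C=\mathbb C_p$. Its tilt $C^\flat$ has valuation ring $\mathcal O^\flat$, maximal ideal $\mathfrak m^\flat$ and residue field $\kappa=\overline{\mathbb F}_p\subset \mathcal O^\flat$. Fix $\varepsilon=(1,\zeta_p,\zeta_{p^2},\dots)\in\mathcal O^\flat$. We denote by $\varphi$ the Frobenius of $W(C^\flat)$. For $x\in\Lambda^\times$, choose a unit $c_x\in\Lambda\otimes W(\kappa)$ with $\varphi c_x=xc_x$. Tensor products with Witt vectors are over $\mathbb Z_p$.

Let $G=\mathrm{GSp}_4$, with symplectic basis $e_1,e_2,f_1,f_2$. The Siegel parabolic is $MN$, where $M=\{\mathrm{diag}(a,\nu\,{}^ta^{-1})\}$ and $N$ consists of the $x(S)=\left(\begin{smallmatrix}1&S\\0&1\end{smallmatrix}\right)$ with $S$ symmetric. We use the following elements and subgroups.

- $u(i)$ and $s_M$ are the elements of $M$ with $\nu=1$ and $a=\left(\begin{smallmatrix}1&i\\0&1\end{smallmatrix}\right)$, $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ respectively, and $N_M=\{u(i)\}$.
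- $A$ is the diagonal torus, with coordinates $(a_1,a_2,\nu)$. We put $B_M=AN_M$ and $B=B_MN$.
- $x_2(j)=x(\mathrm{diag}(0,j))$ and $N'=\{x(S):S_{22}=0\}$. The unipotent radical of the Klingen parabolic is $N_K=N'N_M$.
- In $A$, we put $t_1=(p,p,p)$, $t_2=(p^2,p,p^2)$, $z=(p,p,p^2)$ and $\mu(c)=(c,c,c)$.

A subscript $0$ denotes $\mathbb Z_p$-points, and $B_1$ is the pro-$p$ Sylow subgroup of $B_0$. Finally, $\psi=a_1^{k-3}a_2^{-1}$ and $\delta=a_1^3a_2^3\nu^{-3}$ are characters of $A_0$, and hence of $B_0$.

Until §6.3, the level $K\subset G(\mathbb A_f^p)$ is contained in a principal congruence subgroup of level at least $3$.

## 2. Siegel modular forms and the Igusa variety

### 2.1. Classical and $p$-adic forms

Let $X$ be a smooth projective toroidal compactification over $\mathbb Z_p$ of the Siegel threefold of level $K$, with boundary $\partial X$ and Hodge bundle $\omega$. Put

$$\omega^{a,b}=\mathrm{Sym}^{a-b}\omega\otimes{\det}^b\omega,\qquad S_{a,b}(\Lambda)=H^0(X_\Lambda,\omega^{a,b}(-\partial X)).$$

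Let $\mathbb T$ be the spherical Hecke algebra at the good primes other than $p$. We normalize its action so that the Kodaira–Spencer isomorphism $\omega^{3,3}(-\partial X)\cong\Omega^3_X$ is equivariant.

Let $\mathrm{Ig}$ be the perfect $\mathbb F_p$-scheme of ordinary points $\mathcal A$ equipped with an isomorphism $\mathcal A[p^\infty]\cong\mu_{p^\infty}^2\times(\mathbb Q_p/\mathbb Z_p)^2$ respecting polarizations up to a scalar [CS, §4.3]. The group $M(\mathbb Q_p)$ acts by quasi-isogenies, and $t_1^{-1}$ acts on functions as Frobenius. Let $\mathcal I$ be the ideal of cuspidal elements of $W(\Gamma(\mathrm{Ig},\mathcal O_{\mathrm{Ig}}))$, and put $\mathcal I_\Lambda=\mathcal I\otimes\Lambda$.

Let $\Sigma$ be the space of binary quadratic forms $[m,r,n]$ over $\mathbb Q_p$, and $\Sigma_0$ the lattice of integral ones. The Igusa structure places the exponents of Fourier expansions in $\Sigma$. For a compact open $\Omega\subset\Sigma$, let $1_\Omega$ retain the coefficients with exponent in $\Omega$. This operator preserves $\mathcal I_\Lambda$, by the $q$-expansion principle, since it is a combination of twists by characters. Thus $\mathcal I_\Lambda$ is the module of compactly supported sections of an $M(\mathbb Q_p)$-equivariant sheaf on $\Sigma$.

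The submodule $V_\Lambda=1_{\Sigma_0}\mathcal I_\Lambda$ is Katz's module of cuspidal $p$-adic forms. The forms *of weight $(k,2)$* make up the submodule $\mathcal K_\Lambda\subset V_\Lambda$ on which $B_{M,0}$ acts by $\psi\delta$.

A section $v$ of $\omega^{a,b}(-\partial X)$ over the ordinary locus has components $v_0,\dots,v_{a-b}\in V_\Lambda$ in the basis given by the Igusa structure. We write $v^\natural=v_0$ for the component on which $B_{M,0}$ acts by $a_1^aa_2^bν^{-3}$.

### 2.2. Hecke operators at $p$

For $t\in A(\mathbb Q_p)$, put $[t]=1_{\Sigma_0}\circ t$. With sums over $i$ modulo $p$, define

$$U_1=[t_1],\quad U_-=[zt_1/t_2],\quad U_2=\sum u(i)[t_2],\quad Z=\sum u(i)[t_2/t_1],$$

the last two on $N_{M,0}$-invariants. Put $r_i=r+2im$ and $n_i=n+ir+i^2m$. On Fourier coefficients,

$$\begin{aligned}U_1f[m,r,n]&=f[pm,pr,pn],& U_-f[m,r,n]&=f[m/p,r,pn],\\ U_2f[m,r,n]&=\textstyle\sum_i f[p^2m,pr_i,n_i],& Zf[m,r,n]&=\textstyle\sum_i f[pm,r_i,n_i/p].\end{aligned}$$

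We write these formulas as in level one. In general the right-hand sides are taken at other cusps, and the group elements keep track of this.

Put $T_+=U_1+Z$ and $T'=U_1U_-$. Let $\Xi$ multiply coefficients by the Legendre symbol of $r^2-4mn$. The formulas give

$$U_1Z=U_2,\qquad U_2t_1^{-1}=Z,\qquad U_2\Xi=T'\Xi=0.\tag{2}$$

They also show that $U_2$ commutes with $U_1$ and $Z$, and that $U_-$ commutes with $T'$ and $\Xi$. Counting the $i$ with $p\mid n_i$ gives

$$ZU_-\equiv z(\Xi+1_{p\nmid m}),\qquad\text{and hence}\quad U_2U_-\equiv U_2T'\equiv0\pmod p.\tag{3}$$

Let $T_1,T_2$ be the classical operators in weight $(k,2)$ attached to $t_1,t_2$, normalized to be integral. As with the operator $Q_2$ of [CG], we add a multiple of $z$ to $T_2$ to remove the constant from its Gauss sum. Both operators also act on sections over the ordinary locus. The classical formulas for their effect on Fourier coefficients give, modulo $p$,

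$$T_2=U_2+T^J,\qquad U_2(T_1v)^\natural=T_+U_2v^\natural.\tag{4}$$

Here $T^J=T'+z\Xi$ if $k=2$. If $k>2$, then $T^Jv=(0,\dots,0,T'v_{k-2})$, and $U_2v$ is a vector depending only on $v^\natural$, with $(U_2v)^\natural=U_2v^\natural$. In both cases $U_2T_2=U_2^2$ modulo $p$.

By Hida theory [Hi], $U_1$ and $U_2$ are locally finite. We have $V_\Lambda=V_\Lambda^{\rm ord}\oplus V_\Lambda^{\rm nil}$, with $U_1$ bijective on the first summand and locally nilpotent on the second, and $V_\Lambda^{\rm ord}$ is an admissible $M_0$-module. Hence $V_\Lambda^{\rm ord}$ maps isomorphically to the stalk $J_\Lambda$ of $\mathcal I_\Lambda$ at $0\in\Sigma$. We identify the two.

An *ordinary $p$-adic eigenform* is an eigenvector $f\in\mathcal K_\Lambda$ for $\mathbb T,U_1,U_2$, with $\Lambda f\cong\Lambda$ and with unit eigenvalues for $U_1$ and $U_2$. A classical form $v$ over $E$ is *ordinary* if no power of $U_1U_2$ kills $v^\natural$.

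### 2.3. Associated Galois representations

Let $\mathfrak m\subset\mathbb T$ be the maximal ideal of an absolutely irreducible $\bar\rho$. We use the following known results.

**(G1)** The boundary cohomology of the Siegel threefold vanishes at $\mathfrak m$. Indeed its eigensystems come from $\mathrm{GL}_2$ and $\mathrm{GL}_1$, and so have reducible Galois representations.

**(G2)** Let $\mathbb L_{a,b}$ be the local system of regular highest weight $(a-3,b-3)$. If $\pi^\infty$ occurs in $H^3_c(\mathbb L_{a,b})_{\mathfrak m}\otimes\overline{\mathbb Q}_p$, then its multiplicity space $W_\pi$ has semisimplification $\rho_\pi^{\oplus d}$. Here $d$ is the multiplicity of $\pi^\infty$ in the holomorphic cusp forms of weight $(a,b)$, and $\rho_\pi$ is four-dimensional with distinct Hodge–Tate weights [Ta, We]. On $W_\pi$, Frobenius elements are annihilated by their characteristic polynomials on $\rho_\pi$ [FC, Ch. VII].

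**(G3)** An ordinary $p$-adic eigenform over $E$ belonging to $\mathfrak m$ makes $\bar\rho|_{G_p}$ upper triangular with diagonal (1) [Hi, Ur]. Moreover $\bar\rho$ is self-dual up to twist.

## 3. Jacobi forms in characteristic $p$

### 3.1. Fourier–Jacobi expansions

In this section we may pass to a principal level. The Klingen boundary of $X$ is then an elliptic curve $\mathcal E\to Y$ over a finite union of open modular curves [FC, Ch. IV–V]. Along it, $\omega$ is an extension of a trivial line bundle by the Hodge bundle $\omega_Y$.

A cusp form has a Fourier–Jacobi expansion $(\phi_m)_{m>0}$, with $\phi_m\in H^0(\mathcal E,\mathcal L_m\otimes\omega^{a,b})$. The line bundles $\mathcal L_m$ are multiplicative in $m$ and have positive degree on the fibres. We call any such collection a *holomorphic family*, with no condition at the cusps of $Y$. Scalar families of weight $j$ are defined in the same way using $\omega_Y^j$.

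Since $Y$ is affine and $m>0$, these sheaves have no $H^1$. So holomorphic families lift to characteristic zero. For the same reason, each one of weight $2$ is $v^\natural$ for a holomorphic family $v$ of weight $(k,2)$.

A section of $\omega^{k,2}(-\partial X)$ over the ordinary locus gives a family with poles of bounded order on the supersingular fibres. An element of $\mathcal K_\Lambda$ gives such a scalar family of weight $2$, on using Igusa structures whose first basis vector spans the toric part. This family determines the element.

**Lemma 3.1.1.** *A section of $\omega^{k,2}(-\partial X)$ over the ordinary locus of $X_\Lambda$ whose Fourier–Jacobi expansion is holomorphic lies in $S_{k,2}(\Lambda)$.*

*Proof.* Let $D$ be the divisor of the Hasse invariant on $X_E$. The polar part of the section lies in a sheaf filtered by vector bundles on $D$, so its support is a union of components of $D$. By hypothesis this support misses $\mathcal E$. The rest of the boundary is ordinary. A component of the support would therefore be a complete surface in the open Siegel threefold. There is none, because there $\det\omega$ is ample and $c_1(\omega)^2$ is torsion [vdG]. ∎

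The following device reduces questions about poles to characteristic $p$. Let $\phi$ be a non-holomorphic family over $\Lambda$. Choose a minimal ideal $\mathfrak b$ such that $\phi=\phi_0+\phi_1$, with $\phi_0$ holomorphic and the coefficients of $\phi_1$ in $\mathfrak b$. Apply a non-zero $\Lambda$-linear map $\mathfrak b\to E$ to the coefficients of $\phi_1$. By flatness and minimality, the result $\bar\phi$ is a non-holomorphic family over $E$, which we call a *leading part* of $\phi$. If one of our operators preserves holomorphic families and makes $\phi$ holomorphic, then its reduction makes $\bar\phi$ holomorphic.

The operators of §2.2 act on Fourier expansions of families. In weight $j$,

$$U_2,\qquad U_1+p^{j-2}Z,\qquad U_-+p^{j-1}[z/t_1]\tag{5}$$

are Hecke operators for the Jacobi group, namely the index-changing operators of [EZ, §4] and their adjoints. By lifting and the $q$-expansion principle, any integral multiple of one of them preserves holomorphic families over $\Lambda$. In particular $U_2$ and $T_+$ do so in weight $2$.

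Similarly $T_2$ preserves holomorphic families of weight $(k,2)$. So do its index-lowering and index-preserving parts, which modulo $p$ are $U_2$ and $T^J$.

### 3.2. The weight filtration

Let $\mathcal J_j$ be the space of holomorphic scalar families of weight $j$ over $E$. Multiplication by the Hasse invariant $\mathrm{Ha}$ gives inclusions $\mathcal J_j\subset\mathcal J_{j+p-1}$. Put $F_i=\mathcal J_{2+i(p-1)}$ and $F_\infty=\bigcup F_i$. Thus $F_i$ consists of the families of weight $2$ with poles of order at most $i$.

**Lemma 3.2.1.**

1. *For all $j$, we have $U_1\mathcal J_{3+pj}\subset\mathcal J_{3+j}$, $U_-\mathcal J_{2+pj}\subset\mathcal J_{2+j}$ and $Z\mathcal J_{1+j}\subset\mathcal J_{1+pj}$. In particular, $U_1F_{pi-1}\subset F_i$, $U_-F_{pi}\subset F_i$ and $ZF_i\subset F_{pi+1}$.*
2. *If $\phi\in F_i$ and $Z\phi\in F_{pi}$, then $U_2\phi\in F_{i-1}$.*

*Proof.* For $j=0$, part (1) follows from (5). Let $g(q)$ be a modular form on $Y$, and put $g^*(q)=g(q^p)$. Then

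$$U_1(g^*\phi)=gU_1\phi,\qquad U_-(g^*\phi)=gU_-\phi,\qquad Z(g\phi)=g^*Z\phi.$$

The forms $g$ of weight $j$ generate $\omega_Y^j$, and the $g^*$ generate $\omega_Y^{pj}$. This gives (1) in general.

For (2), choose $g\in H^0(Y,\omega_Y^2)=H^0(Y,\Omega^1_Y)$ vanishing to order exactly $p-1$ at each supersingular point. Its image $Ug$ under the Cartier operator vanishes at none of them. Comparing coefficients gives

$$U_1(g\cdot Z\phi)=Ug\cdot U_2\phi.$$

Put $j=2+i(p-1)$. The family $g\cdot Z\phi\in\mathcal J_{3+p(j-1)}$ is divisible by $\mathrm{Ha}^p$, so it lies in $\mathcal J_{3+p(j-p)}$. By (1), the family $Ug\cdot U_2\phi\in\mathcal J_{j+2}$ lies in $\mathcal J_{j+2-(p-1)}$. Hence $\mathrm{Ha}$ divides $U_2\phi$. ∎

**Corollary 3.2.2.** *Let $\phi\in F_\infty$, $\lambda\in E^\times$ and $c\in E$.*

1. *If $U_2\phi\equiv\lambda\phi$ and $T_+\phi\equiv c\phi$ modulo $F_0$, then $\phi\in F_0$.*
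2. *If $U_2\phi=\lambda\phi$ and $Z\phi=c\phi$, then $\phi=0$.*

*Proof.* Suppose $\phi\ne0$, and let $i$ be minimal with $\phi\in F_i$.

In (1), if $i\ge1$, then $Z\phi=T_+\phi-U_1\phi\in F_i\subset F_{pi}$. The lemma gives $\phi\in F_{i-1}$, a contradiction.

In (2), the same argument excludes $i\ge0$. Since $U_1Z=U_2$, we have $c\neq0$, and so $\phi\in F_{pi+1}$. This excludes $i<0$. ∎

### 3.3. The index-preserving operator

We now work in the generalized $\bar z$-eigenspace of the operator $z$, which has finite order.

**Proposition 3.3.1.** *Let $\lambda\in E^\times$, with $\lambda\neq\pm\bar z$ if $k=2$. Let $v$ be a family of weight $(k,2)$ over $E$ with poles of bounded order. If $(\lambda-T^J)v$ is holomorphic, then so is $v$.*

*Proof.* We may suppose that $v$ has a single index $m$.

Suppose first that $k>2$. Replacing $v$ by $\lambda^{-1}T^Jv$, we may regard it as a scalar family of weight $k$, on which $T^J=U_1U_-$. Any $\mathcal J_j$ is contained in some $\mathcal J_{2+pj'}$ with $2+pj'\le j+(p-1)^2$. So by Lemma 3.2.1, $U_-$ lowers every weight $j>p+1$. By (5), $U_1$ preserves every weight $j\ge3$. Hence $T^J$ strictly lowers any positive pole order, and $v$ is holomorphic.

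Suppose next that $k=2$ and $p^2\mid m$. For an index divisible by $p$, the bundle $\mathcal L_m$ is a $p$-th power, and so has a canonical relative connection $\nabla:\mathcal J_j\to\mathcal J_{j+1}$. It multiplies coefficients by $r$. Thus $\nabla$ commutes with $U_-$, and $\nabla^{p-1}=\Xi=\Xi^2$ on expansions. We claim that

$$\phi\in F_1\ \text{ and }\ \nabla\phi\in\mathcal J_3\quad\Longrightarrow\quad\phi\in F_0+\Xi F_0.\tag{6}$$

On a supersingular fibre, Frobenius is an $\alpha_p$-torsor, and $\mathcal L_m$ is the pull-back under it of a line bundle $\mathcal L'$ of positive degree. The kernels of the powers of $\nabla$ filter the direct image of $\mathcal L_m$, with all graded pieces isomorphic to $\mathcal L'$. Since $H^1(\mathcal L')=0$, every horizontal section on the fibre lies in the image of $\nabla^{p-1}$. Sections on the supersingular fibres extend over $Y$, so (6) follows.

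Put $y=(\lambda-z\Xi)v$. By (2), we have $(\lambda-T')y=\lambda(\lambda-T^J)v\in F_0$. Lemma 3.2.1 gives $T'F_i\subset F_{i-1}$ for $i\geq 2$, so $y\in F_1$. In index $m$ we have $T'=U_-U_1$, and the index of $U_1y\in F_1$ is still divisible by $p$. Therefore

$$\nabla T'y=U_-\nabla U_1y\in U_-\mathcal J_{p+2}\subset\mathcal J_3.$$

By (6), $T'y$ lies in the $\Xi$-stable space $F_0+\Xi F_0$. Hence so do $y$ and $v=(\lambda-z\Xi)^{-1}y$. On $(F_0+\Xi F_0)/F_0$, the operator $T^J$ acts as $z$. Thus $v\in F_0$.

Finally let $k=2$ and let $m$ be arbitrary. The operator $U_-$ preserves $F_0$ and commutes with $T^J$, so the previous case gives $U_-^2v\in F_0$. By (3),

$$T^J=T_+U_--z1_{p\nmid m}.$$

Applying this to $U_-v$ gives $\lambda U_-v\in F_0$. Applying it to $v$ then gives $(\lambda+z1_{p\nmid m})v\in F_0$. ∎

## 4. Étale cohomology at Borel level

For a compact subgroup $H\subset G(\mathbb Q_p)$, let $H^i_c(H,-)$ be the direct limit of the compactly supported cohomology of the open Siegel threefolds over $\overline{\mathbb Q}$ of level $KK_p$, for $K_p\supset H$. It is the $H$-cohomology of the cohomology complex at infinite level.

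### 4.1. A vanishing theorem

Let $\mathcal X$ be the perfectoid minimal compactification over $C$, let $j$ be the inclusion of its interior, and let $\pi_{\rm HT}:\mathcal X\to\mathrm{Fl}$ be the Hodge–Tate map to the variety of Lagrangian planes [Sc, §3]. The higher direct images of $j_!(\mathcal O^+/p)$ on $|\mathrm{Fl}|$ are almost zero. We denote its direct image by $\mathcal F$.

Let $x_0\in\mathrm{Fl}$ be the point fixed by $MN$. By [Sc, §§3.2–3.3] and [CS, §4], the fibre over $x_0$ agrees, up to points of higher rank, with the affinoid perfectoid space $\mathcal Z$ whose tilted ring of functions is $\Gamma(\mathrm{Ig},\mathcal O_{\mathrm{Ig}})\widehat\otimes C^\flat$. In particular, $\mathcal F_{x_0}$ is almost $\mathcal I\otimes\mathcal O_C/p$. The group actions can be read off on the Mumford family:

- $M(\mathbb Q_p)$ acts through the first factor.
- $x(S)$ multiplies the coefficient of exponent $\xi$ by $\varepsilon^{\mathrm{tr}(S\xi)}$.
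- For $\sigma\in G_p$, the element $\tilde\sigma=\sigma\mu(\chi(\sigma))$ acts through the second factor.

**Lemma 4.1.1.** *Let $B'\subset B$ be a connected algebraic subgroup of codimension $c$ containing $A$. Let $H\subset B_1$ be closed, and let $\mathcal M$ be a smooth $\mathbb F_p[H]$-module which is acyclic for all closed subgroups of $H\cap B'$. Then $H^i(H,\mathcal M)=0$ for $i>c$.*

*Proof.* Adjoining root groups in order of decreasing height gives a chain $B'=B^{(0)}\subset\dots\subset B^{(c)}=B$. We show by induction that closed subgroups of $H\cap B^{(j)}$ have no cohomology with coefficients in $\mathcal M$ above degree $j$.

The action on the line $B^{(j+1)}/B^{(j)}$ gives a homomorphism $B^{(j+1)}\to\mathbb G_a\rtimes\mathbb G_m$, under which $B^{(j)}$ is the preimage of $\mathbb G_m$. Let $H'\subset H\cap B^{(j+1)}$ be closed, with image $\bar H$ and kernel $H''$. Then $\bar H$ is a torsion-free pro-$p$ Lie group of dimension at most $2$, and the inductive hypothesis applies to $H''$. If $\dim\bar H\le1$, the Hochschild–Serre spectral sequence finishes the step.

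Otherwise $\Gamma=\bar H\cap\mathbb G_m$ is isomorphic to $\mathbb Z_p$. Put $\mathcal N=H^j(H'',\mathcal M)$. By Poincaré duality, $H^{j+2}(H',\mathcal M)=H^2(\bar H,\mathcal N)=\mathcal N_{\bar H}$. This is a quotient of

$$\mathcal N_\Gamma=H^1(\Gamma,\mathcal N)=H^{j+1}(H'\cap B^{(j)},\mathcal M)=0.\qquad∎$$

**Lemma 4.1.2.** *Let $L'$ be an $A$-stable Lagrangian plane, let $y\in|\mathrm{Fl}|$ be transverse to $L'$, and let $H\subset B_1$ be a closed subgroup fixing both. Then $H^i(H,\mathcal F_y)$ is almost zero for $i>0$.*

*Proof.* Conjugate by a Weyl element, and then by a torus element contracting the big cell. We may then assume that $H\subset\Gamma_0(p^\infty)$, and that a neighbourhood of $y$ has preimage in the overconvergent anticanonical locus of $\mathcal X$. The quotient of this locus by $\Gamma_0(p^\infty)$ is affinoid perfectoid [Sc, §3.2]. Let $R$ be its ring of integral functions. Let $\mathfrak a\subset R$ be the perfectoidized ideal of the union of the boundary and the locus $p=0$.

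The finite layers of the tower over $R$ are Galois away from $\mathfrak a$. By the almost purity theorem [BS, Theorem 10.9], their perfectoidizations are $\mathfrak a$-almost Galois. So, modulo $p$, each element of $\mathfrak a$ is a trace from every layer. Summing over cosets shows that it is also a trace for every finite quotient of $H$.

Put $\mathcal R=(\pi_{{\rm HT}*}\mathcal O^+/p)_y$. It follows that $\mathfrak a$ kills $H^i(H,\mathcal R)$ for $i>0$. Now $\mathcal F_y$ is almost $\mathfrak a\otimes^{L}_R\mathcal R$, so $R\Gamma(H,\mathcal F_y)$ is almost $\mathfrak a\otimes^L_RR\Gamma(H,\mathcal R)$. The functor $\mathfrak a\otimes^L_R-$ kills $R/\mathfrak a$-modules [BS, §10.1]. Hence the last complex lies in degrees at most $0$. ∎

Taking $y=x_0$ shows that $\mathcal I_E$ is acyclic for every closed subgroup of $B_1\cap M$. By dévissage and passage to direct summands,

$$\mathcal I_\Lambda,\ V_\Lambda\text{ and }J_\Lambda\text{ are acyclic for every closed subgroup of }B_1\cap M.\tag{7}$$

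**Proposition 4.1.3.** *Let $H\subset B_1$ be closed. Then $H^i_c(H,\mathbb F_p)=0$ for $i>3$, and the map $H^3_c(H,\mathbb F_p)\otimes\mathcal O_C/p\to H^3(H,\mathcal F_{x_0})$ is almost surjective.*

*Proof.* We follow [CGJ, §4]. By the primitive comparison theorem, $H^*_c(H,\mathbb F_p)\otimes\mathcal O_C/p$ is almost the hypercohomology of a complex on $|\mathrm{Fl}|/H$. Its stalk at the orbit of $y$ is $R\Gamma(H_y,\mathcal F_y)$, where $H_y$ is the stabilizer of $y$. Moreover, a sheaf supported on the image of a Schubert variety of dimension $c$ has no cohomology above degree $c$.

The points of the Schubert cell of dimension $c$ are transverse to an $A$-stable Lagrangian $L'$ whose stabilizer in $B$ has codimension $3-c$. By the two lemmas, the $i$-th cohomology sheaf of the complex is almost supported on the Schubert variety of dimension $3-i$. So the hypercohomology spectral sequence is almost zero in total degree greater than $3$. Its edge map to $E_2^{0,3}=H^3(H,\mathcal F_{x_0})$ is therefore almost surjective. ∎

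### 4.2. The symbol map

Put $Q=W(C^\flat)/W(\mathfrak m^\flat)$, and let $\Phi=t_1^{-1}\otimes\varphi$ be the total Frobenius on $\mathcal I_\Lambda\otimes Q$. Since $\Phi-1$ is bijective on topologically nilpotent elements, Artin–Schreier–Witt theory gives

$$R\Gamma(\mathcal Z,j_!\Lambda)\cong\big[\mathcal I_\Lambda\otimes Q\xrightarrow{\ \Phi-1\ }\mathcal I_\Lambda\otimes Q\big].\tag{8}$$

For a $U_1$-stable submodule $J'\subset J_\Lambda$, put $\mathbb V(J')=(J'\otimes W(\kappa))^{\Phi=1}$. By Lang's theorem, $\mathbb V$ is exact and preserves lengths, and $\Phi-1$ is surjective on $J'\otimes Q$. Its kernel there is $\mathbb V(J')$, because $\varphi$ increases absolute values greater than $1$. On $\mathbb V(J')$ we have $\varphi=U_1$.

Let $\mathbf H_\Lambda=H^3_c(B_0,\Lambda(\psi^{-1}))$ and $\mathcal K_\Lambda^{\rm ord}=\mathcal K_\Lambda\cap V_\Lambda^{\rm ord}$. Given a class in $\mathbf H_\Lambda$, restrict it to $N_0$ and to $\mathcal Z$, project to the first term of (8), and take the stalk at $0\in\Sigma$. This gives a $\Phi$-invariant element of $H^3(N_0,J_\Lambda\otimes Q)\cong J_\Lambda\otimes Q$. As $B_{M,0}$ acts on $H^3(N_0,\mathbb Z_p)$ by $\delta^{-1}$, we obtain the *symbol map*

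$$s:\mathbf H_\Lambda\longrightarrow\mathbb V(\mathcal K^{\rm ord}_\Lambda).$$

It commutes with $\mathbb T$, $U_1$ and $U_2$, since corestriction in top degree is the natural map of coinvariants. We have $\psi\delta(\mu(c))=c^{k-1}$, so the description of $\tilde\sigma$ gives

$$s(\sigma e)=\big(\chi^{1-k}\mathrm{ur}(U_1)\big)(\sigma)\,s(e)\qquad(\sigma\in G_p).\tag{9}$$

**Proposition 4.2.1.** *For $\Lambda=E$, the map $s$ is surjective.*

*Proof.* The kernel of $\mathcal I_E\to J_E$ is a direct summand as an $M_0$-module, so it satisfies (7). Lemma 4.1.1 with $B'=B_M$ therefore shows that

$$H^3(B_1,\mathcal I_E\otimes\mathcal O_C/p)\to H^3(B_1,J_E\otimes\mathcal O_C/p)$$

is surjective. By (7), the $\psi$-eigenspace of the target is $\mathcal K^{\rm ord}_E\otimes\mathcal O_C/p$. Proposition 4.1.3 now gives an almost surjection $\mathbf H_E\otimes\mathcal O_C/p\to\mathcal K_E^{\rm ord}\otimes\mathcal O_C/p$.

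This map is the linear extension of $s$. Indeed, in defining $s$ we may replace $C^\flat/\mathfrak m^\flat$ by $C^\flat/p^\flat\mathcal O^\flat$, which contains $\mathcal O_C/p$. Both maps are then induced by the inclusion of the constants.

The cokernel is thus $\mathrm{coker}(s)\otimes_{\mathbb F_p}\mathcal O_C/p$. This is almost zero only if $\mathrm{coker}(s)=0$. ∎

### 4.3. Étale classes associated to eigenforms

**Proposition 4.3.1.** *Let $f$ be an ordinary $p$-adic eigenform over $\Lambda$ satisfying (I). There is an associated representation $\rho_f:G_{\mathbb Q}\to\mathrm{GL}_4(\Lambda)$, and a Galois-equivariant map $\rho_f\to\mathbf H_\Lambda$. Its image consists of eigenvectors with the eigenvalues of $f$, and contains a class $e_f$ with $s(e_f)=f\otimes c_\alpha$.*

*Proof.* Let $\mathfrak n\subset\mathbb T[U_1,U_2]$ be the maximal ideal of $f$. Let $\mathrm{Iw}$ be the Iwahori subgroup and $\mathrm{Iw}_1$ its pro-$p$ radical.

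Let $K_p$ be $\mathrm{Iw}_1$ or its conjugate by the longest Weyl element. The ordinary part of $H^i_c(K_p,E)$ injects into $H^i_c(K_p\cap B,E)$, since a class dying there is killed by a power of $U_1U_2$. So it vanishes for $i>3$. Poincaré duality exchanges the ordinary parts for these two groups. With (G1), this shows that $H^*_c(\mathrm{Iw}_1,E)_{\mathfrak n}$ is concentrated in degree $3$.

Choose a sufficiently regular weight $(a,b)$ such that $a_1^{a-3}a_2^{b-3}=\psi$ as a $\Lambda$-valued character, and put $\mathbf H'=H^3_c(\mathrm{Iw},\mathbb L_{a,b})_{\mathfrak n}$. By the independence of weight and level in Hida theory [TU], $\mathbf H'$ is free over $\mathcal O$ and $\mathbf H_{\Lambda,\mathfrak n}=\mathbf H'\otimes\Lambda$.

We claim that the spaces $W_\pi$ in (G2) are semisimple; the argument is Nekovář's [Ne]. Since $\rho_\pi$ is not induced and has distinct Hodge–Tate weights, it remains irreducible on open subgroups. Let $\mathcal G$ be the connected algebraic monodromy group of $W_\pi$, and $\mathcal U$ its unipotent radical. By Sen's theorem, a generic element of a maximal torus has distinct eigenvalues on $\rho_\pi$. By the congruence relation, any element of $\mathcal G$ with this property is semisimple. So the torus has trivial centralizer in $\mathcal U$. But every constituent of $\mathrm{Lie}\,\mathcal U$ occurs in $\mathrm{End}(\rho_\pi)$, so is a representation of an adjoint group and has a zero weight. Thus $\mathcal U=1$, proving the claim.

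Let $\mathbb T'$ be the image of $\mathbb T[U_1,U_2]$ in $\mathrm{End}(\mathbf H')$. By the claim and [Ca], we have $\mathbf H'=\rho'\otimes_{\mathbb T'}\mathcal N$, where $\rho'$ is free of rank four over $\mathbb T'$ and Galois acts trivially on $\mathcal N$. By (G2), the $\mathcal O$-rank of $\mathcal N$ is the dimension of the $\mathfrak n$-part of the holomorphic cusp forms of weight $(a,b)$ and Iwahori level. These embed in the $p$-adic forms. Reducing a saturated lattice gives

$$\mathrm{rank}_{\mathcal O}\,\mathcal N\le\dim_E\mathcal K_{E,\mathfrak n}.$$

By (7), $\mathcal K_{\Lambda,\mathfrak n}$ is free over $\Lambda$ with reduction $\mathcal K_{E,\mathfrak n}$. By Proposition 4.2.1 and Nakayama's lemma, $s$ maps $\mathbf H'\otimes\Lambda$ onto $\mathbb V(\mathcal K_{\Lambda,\mathfrak n})$. The character $\chi^{1-k}\mathrm{ur}(\bar\alpha)$ occurs only once in (1). So the largest quotient of $\rho'\otimes\Lambda$ on which $G_p$ acts as in (9) is generated by a single vector $y$. Therefore

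$$\mathcal N\otimes\Lambda\to\mathbb V(\mathcal K_{\Lambda,\mathfrak n}),\qquad \mathbf n\mapsto s(y\otimes \mathbf n)$$

is surjective, and it is bijective by the inequality. The preimage $\mathbf n$ of $f\otimes c_\alpha$ is then an eigenvector, and defines a homomorphism $\mathbb T'\to\Lambda$. Take $\rho_f=\rho'\otimes_{\mathbb T'}\Lambda$, the map $x\mapsto x\otimes \mathbf n$, and $e_f=y\otimes \mathbf n$. ∎

## 5. Companion forms

### 5.1. A Kirillov functional

Let $L\subset\Sigma$ be the line of exponents $[0,0,n]$. Restrict the sheaf $\mathcal I_\Lambda$ to $L$, and let $\mathcal Y$ be the module of its $N_{M,0}$-invariant sections with compact support. Let $\mathcal Y^\times$ be the part supported on $n\in\mathbb Z_p^\times$. With $J^u=J_\Lambda^{N_{M,0}}$, there is an exact sequence

$$0\to\bigoplus_{i\in\mathbb Z}t_1^i\mathcal Y^\times\to\mathcal Y\to J^u\to0.\tag{10}$$

Define the *depletion* $\mathrm{dep}:J^u\to\mathcal Y^\times$ by restricting an element of $V_\Lambda^{\rm ord}$ to $\mathbb Z_p^\times\subset L$. It commutes with $\mathbb T$, $A_0$ and $U_2$. The second condition in Theorem 1 says that $\mathrm{dep}\,f'=\mathrm{dep}\,f$.

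**Lemma 5.1.1.** *Let $g\in J^u$ be a $U_2$-eigenvector with unit eigenvalue. If $\mathrm{dep}\,g=0$, then $ZU_1g=U_2g$.*

*Proof.* The form $g-t_1^{-1}U_1g$ is the part of $g$ with primitive exponents. Its support is compact and misses $L$, so it is killed by a power of $U_2$. Now use $U_2t_1^{-1}=Z$, and the fact that $U_2$ commutes with $Z$ and $U_1$. ∎

Tensor (10) with $Q$ and apply $\Phi-1$. On the first term this map is injective, with cokernel $\mathcal Y^\times\otimes Q$. On the last it is surjective, with kernel $\mathbb V=\mathbb V(J^u)$. For $F\in\mathbb V$, the element $(1-\Phi)F$ of $V_\Lambda\otimes W(\kappa)$ is the primitive part of $F$. So the connecting map is $-\mathrm{dep}$, and

$$\mathcal H:=(\mathcal Y\otimes Q)/(\Phi-1)=(\mathcal Y^\times\otimes Q)/\mathrm{dep}\,\mathbb V.\tag{11}$$

On $\mathcal H$, the element $t_1$ acts as $\varphi$, and $x_2(j)$ acts as multiplication by $[\varepsilon]^{jn}$, where $n$ is the coordinate on $\mathbb Z_p^\times$. Put $\vartheta=[\varepsilon]^n-1$.

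The group $N_{K,0}$ has dimension three. So $H^3(N_{K,0},\mathcal I_\Lambda\otimes Q)$ is a module of coinvariants. It vanishes because the $N_{M,0}$-coinvariants of $\mathcal I_\Lambda$ vanish, by (7). Hence (8) gives a map

$$H^3_c(N_{K,0},\Lambda)\to H^2(N_{K,0},\mathcal I_\Lambda\otimes Q)/(\Phi-1).$$

Restrict to $N'_0\cong\mathbb Z_p^2$, whose $H^2$ is the module of coinvariants. Then restrict to $L$, where $N_0'$ acts trivially. This defines

$$\ell:H^3_c(N_{K,0},\Lambda)\longrightarrow\mathcal H.$$

The elements $t$ of the Klingen Levi subgroup with $tN_{K,0}t^{-1}\subset N_{K,0}$ form a monoid. It acts smoothly on the source, by conjugation followed by corestriction. By construction,

$$\ell(x_2(j)e)=[\varepsilon]^{jn}\ell(e),\qquad\ell(t_1e)=\varphi\ell(e),\qquad\sigma\ell(e)=\chi(\sigma)^2\ell(\tilde\sigma e)\tag{12}$$

for $j\in\mathbb Z_p$ and $\sigma\in G_p$. Here $\sigma$ acts on $\mathcal H$ through $Q$, and $\chi^2$ comes from $H^2(N'_0,\mathbb Z_p)$. We use the same letter for a class in $\mathbf H_\Lambda$ and for its restriction to $N_{K,0}$.

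**Lemma 5.1.2.** *Let $e\in\mathbf H_\Lambda$ satisfy $U_1e=\alpha e$ with $\alpha\in\Lambda^\times$, and put $D=\mathrm{dep}\,s(e)$. Then $\ell(e)=D/\vartheta$, for a suitable choice of the sign of $s$.*

*Proof.* The restriction of $e$ to $N_{K,0}\rtimes x_2(\mathbb Z_p)$ gives a $1$-cocycle in the Koszul complex of $\Phi-1$ and $x_2(1)-1$ on $\mathcal Y\otimes Q$. This is a pair $(x,y)$ with $(\Phi-1)x=\vartheta y$, where $y$ represents $\ell(e)$ and $x$ lifts $-s(e)$.

By (11) we may take $y\in\mathcal Y^\times\otimes Q$. Then $x+s(e)$ lies in $\bigoplus t_1^i\mathcal Y^\times\otimes Q$, and its image under $\Phi-1$ lies in the summand $i=0$. So it is zero, and $\vartheta y=D$.

Put $y'=y-D/\vartheta$ and $\mathsf U=(\varphi(\vartheta)/\vartheta)\varphi$. The relation $\sum_{i=0}^{p-1}x_2(i)t_1e=\alpha e$ gives $\mathsf Uy\equiv\alpha y$ modulo $\mathrm{dep}\,\mathbb V$, which is a $\mathsf U$-stable submodule. Since $\varphi D=\alpha D$, the same congruence holds for $y'$.

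Now $y'$ is killed by $\vartheta$, so its coefficients have the form $b/([\varepsilon]-1)$ with $b\in W(\mathfrak m^\flat)$. Up to a unit, $\mathsf U^r$ replaces $b$ by $\varphi^r(b)$. Hence $\mathsf U^ry'=0$ for large $r$, and $y'\in\mathrm{dep}\,\mathbb V$. ∎

### 5.2. The Weyl translate

Let $w=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ act on $\langle e_2,f_2\rangle$. For $r$ with $p^r\Lambda=0$, put

$$\mathsf g(\tau)=\frac1{\tau^{p^r}-1}\sum_{0<j<p^r,\ p\nmid j}\frac{\tau^j}j\ \in\ \Lambda\big[\tau,(\tau-1)^{-1}\big].$$

**Lemma 5.2.1.** *For $n\in\mathbb Z_p^\times$, we have $\mathsf g(\tau^n)-\mathsf g(\tau)\in\Lambda[[\tau-1]]$. Over $E$, the pole of $\mathsf g$ at $\tau=1$ has order exactly $p-1$.*

*Proof.* Expanding at $\tau=0$ shows that

$$\mathsf g(\tau)=\frac1p\log\frac{(1-\tau)^p}{1-\tau^p}.$$

The series $c(\tau)=(\tau^n-1)/(\tau-1)$ is a unit of $\mathbb Z_p[[\tau-1]]$. The difference in question is $p^{-1}\log(c(\tau)^p/c(\tau^p))$, which is integral.

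Over $E$ we may take $r=1$. The sum $\sum\tau^j/j$ vanishes at $\tau=1$ since $p$ is odd, and its derivative there is $-1$. ∎

**Lemma 5.2.2.** *In Lemma 5.1.2, suppose also that $U_2e=\alpha\beta e$. Then*

$$(\varphi-\beta)\,\varphi^{-1}\ell(we)=D\cdot \mathsf g([\varepsilon]^n)\quad\text{in }\mathcal H.\tag{13}$$

*Proof.* Write $t=t_1$. Take $r$ so large that $p^r\Lambda=0$, and that $e$ is fixed by the lower unipotent matrices on $\langle e_2,f_2\rangle$ which are trivial modulo $p^r$. We have

$$\alpha^rwe=\sum_{i\bmod p^r}wx_2(i)t^re.$$

The terms with $p\mid i$ add up to $\alpha^{r-1}wte$. If $i$ is a unit and $j=-1/i$, then

$$wx_2(i)t^r=x_2(j)t^r\begin{pmatrix}j&0\\-p^r&j^{-1}\end{pmatrix},$$

and the last matrix acts on $e$ through $\psi$, as $j^{-1}$. Apply $t$ and use $twt=wt_2$. We obtain

$$(t-\beta)we=\alpha^{-r}\,t\sum_{j\in(\mathbb Z/p^r)^\times}j^{-1}x_2(j)t^re.$$

By (12) and Lemma 5.1.2, we have $\ell(t^re)=\alpha^rD/([\varepsilon]^{np^r}-1)$. Applying $\ell$ gives (13). ∎

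### 5.3. Proof of Theorem 1

Since $\varphi$ increases absolute values greater than $1$, the map $\varphi-\beta$ is injective on $\mathcal Y^\times\otimes W(C^\flat)/W(\mathcal O^\flat)$. Thus, for $y\in\mathcal Y^\times\otimes Q$,

$$(\varphi-\beta)y\in\mathcal Y^\times\otimes W(\kappa)\quad\Longrightarrow\quad y\in\mathcal Y^\times\otimes W(\kappa).\tag{14}$$

Such a $y$ is fixed by $I_p$.

Using Proposition 4.3.1, define $\theta:\rho_f\to\mathcal H$ by $\theta(e)=\varphi^{-1}\ell(we)$. The element $\mu(c)$ acts on $we$ by $c^{k-3}$. So (12) gives

$$\sigma\theta(e)=\chi(\sigma)^{k-1}\theta(\sigma e).\tag{15}$$

We first show that $\theta(e_f)$ is fixed by $I_p$. Choose $\sigma\in I_p$ such that $\chi(\sigma)^{k-1}-1$ is a unit, and let $e\in W_0$. By (9), $s(e)=0$. By (13) and (14), $\sigma$ fixes $\theta(e)$, and then (15) gives $\theta(e)=0$. So $\theta$ factors through $\chi^{1-k}\otimes W_1$. Since $W_1$ is unramified, (15) shows that $I_p$ fixes the image of $\theta$.

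We next compute $\theta(e_f)$. Put $d=\mathrm{dep}\,f$, and choose $\eta\in\Lambda\otimes W(C^\flat)$ with

$$(\varphi-\beta)\eta=c_\alpha\,\mathsf g([\varepsilon]).$$

By (13), (14) and Lemma 5.2.1, the class $\theta(e_f)$ is represented by the sum of $d\otimes\eta$ and an element of $\mathcal Y^\times\otimes W(\kappa)$. Its invariance therefore means that

$$d\otimes(\sigma\eta-\eta)\in\mathrm{dep}\,\mathbb V\qquad\text{for all }\sigma\in I_p.$$

The group $I_p\cap\ker\chi$ is the absolute Galois group of the field of norms $\kappa((\varepsilon-1))$. For $\sigma$ in this group, $\sigma\eta-\eta$ is killed by $\varphi-\beta$, and so lies in $\Lambda c_\beta$. We claim that it is a unit for some $\sigma$. If not, the reduction $\bar\eta$, which is separable over the field of norms, would lie in $E\otimes\kappa((\varepsilon-1))$. The order of the pole of $(\varphi-\bar\beta)\bar\eta$ would then be divisible by $p$, whereas it is $p-1$ by Lemma 5.2.1. We conclude that

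$$d\otimes c_\beta=\mathrm{dep}\,F\qquad\text{for some }F\in\mathbb V.\tag{16}$$

It remains to arrange that $F$ is an eigenvector. Let $\mathbb T^+$ be the commutative $\Lambda$-algebra generated by $\mathbb T$, $A_0$, $U_1$ and $U_2$. It acts locally finitely on $\mathbb V$. It also acts on $\mathcal Y^\times\otimes W(\kappa)$, with $U_1$ acting as $\varphi$, and $\mathrm{dep}|_{\mathbb V}$ is $\mathbb T^+$-linear. The element $d\otimes c_\beta$ has the eigenvalues of $f$, except that $U_1$ acts by $\beta$. Let $\mathfrak n'$ be the corresponding maximal ideal. We may replace $F$ by its component in $\mathbb V_{\mathfrak n'}$.

The map $\mathrm{dep}$ is injective on $\mathbb V_{\mathfrak n'}$. Indeed, a non-zero element of its kernel killed by $\mathfrak n'$ would give an ordinary eigenform $g\in\mathcal K_E$ with $\mathrm{dep}\,g=0$. By Lemma 5.1.1, $g$ would be an eigenvector for $Z$, contrary to Corollary 3.2.2(2).

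So $F$ is unique, and is an eigenvector with $\varphi F=\beta F$. Therefore $F=f'\otimes c_\beta$, where $f'$ has the required eigenvalues and $\mathrm{dep}\,f'=\mathrm{dep}\,f$. The same injectivity at the maximal ideal of $f$ shows that $\Lambda d\cong\Lambda$, whence $\Lambda f'\cong\Lambda$. ∎

## 6. Modularity in weight $(k,2)$

### 6.1. Holomorphy at Klingen level

**Proposition 6.1.1.** *Assume (I) and (U). Then $h=\alpha f-\beta f'$ has a holomorphic Fourier–Jacobi expansion.*

*Proof.* We have $h=U_1(f-f')$ and $U_2h=\alpha\beta h$. Lemma 5.1.1 gives $Zh=\alpha\beta(f-f')$. Hence

$$T_+h=\alpha^2f-\beta^2f'+\alpha\beta(f-f')=(\alpha+\beta)h.$$

If the expansion were not holomorphic, a leading part would contradict Corollary 3.2.2(1). ∎

**Remark 6.1.2.** Condition (II) has not been used so far. It is needed only to descend from Klingen level, where the theory of [Pi, BCGP1] is set, to level prime to $p$.

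### 6.2. Descent to level prime to $p$

Assume (I) and (II), and put $\lambda=\bar\alpha\bar\beta$. Let $\mathcal S_\Lambda$ be the module of sections of $\omega^{k,2}(-\partial X)$ over the ordinary locus.

The operator $T_2$ is locally finite on $\mathcal S_\Lambda$. It suffices to see this over $E$. There every section is a classical form of large weight, where the classical operator reduces to $T_2$ if $k>2$, and to $U_2+T'$ if $k=2$. In the second case we also use $(U_2+T')\Xi=0$ and $\Xi^3=\Xi$.

Let $\mathcal S^\lambda_\Lambda$ and $\mathcal K^\lambda_\Lambda$ be the localizations at $(\mathfrak m,T_2-\lambda)$ and $(\mathfrak m,U_2-\lambda)$ respectively. Let $\iota(v)$ be the projection of $v^\natural$ to $\mathcal K_\Lambda^\lambda$.

**Lemma 6.2.1.** *The map $\iota:\mathcal S^\lambda_\Lambda\to\mathcal K^\lambda_\Lambda$ is a $\mathbb T$-linear isomorphism.*

*Proof.* By (7), both sides are exact in the coefficients, so we may take $\Lambda=E$. The map $v\mapsto U_2v^\natural$ intertwines $T_2$ with $U_2$, and so equals $U_2\iota$ on $\mathcal S_E^\lambda$.

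Let $h\in\mathcal K_E^\lambda$. Since $h$ lies in the image of every power of $U_2$, it is an eigenvector for the Iwahori subgroup of $M_0$. On such vectors $U_2=T_s\Pi$, where

$$T_s=\sum_i u(i)s_M,\qquad\Pi=s_M[t_2],\qquad\Pi^2=zU_1^2.$$

Suppose that $k>2$. Then $\mathrm{Sym}^{k-2}$ is an irreducible representation of $\mathrm{GL}_2(\mathbb F_p)$, so $v\mapsto v^\natural$ is injective. By (4) this map is $\iota$. The vector $h$ lies in the image of $T_s$, which is the standard intertwining operator between principal series of $\mathrm{GL}_2(\mathbb F_p)$. It therefore generates a copy of $\mathrm{Sym}^{k-2}\otimes\det^2$. So $h=v^\natural$ for some $v$, necessarily in $\mathcal S_E^\lambda$.

Suppose that $k=2$, so that $\mathcal S_E$ is an $M_0$-eigenspace in $V_E$. Then $v=(1+T_s)\Pi h$ lies in $\mathcal S_E$. As $T_s^2=-T_s$, we have $T_sh=-h$, and hence

$$U_2v=(U_2^2-zU_1^2)h.$$

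By (G3), the eigenvalues of $U_1$ on $\mathcal K^\lambda_E$ lie in $\{0,\bar\alpha,\bar\beta\}$. So $U_2^2-zU_1^2$ is invertible there, by (II). Projecting $v$ to $\mathcal S_E^\lambda$ proves surjectivity.

For injectivity, suppose that $U_2v=0$ and $T_2v=\lambda v$. Then $y=(\lambda-z\Xi)v=T'v$ lies in $\mathcal S_E$, and satisfies $U_2y=0$ and $\Pi y=T'y=\lambda y$. Hence $(\lambda^2-zU_1^2)y=0$.

The eigenvalues of $U_1$ on the module generated by $y$ also lie in $\{0,\bar\alpha,\bar\beta\}$. Indeed, in large parallel weight, $U_1$ and $U_2+T'$ are the reductions of the classical operators. A system of non-zero eigenvalues for them lifts to an ordinary eigenform in characteristic zero, and (G3) applies to its ordinary stabilization. Thus $y=0$ by (II), and $v=0$ because $\lambda\neq0,\pm\bar z$. ∎

### 6.3. Proofs of Theorems 2 and 3

*Proof of Theorem 2.* Let $h=\alpha f-\beta f'$ and $v=\iota^{-1}(h)$. Then $v$ has the same $\mathbb T$-eigenvalues as $f$. Also $\Lambda v\cong\Lambda$, since $(U_1-\beta)h=\alpha(\alpha-\beta)f$. By Lemma 3.1.1, it suffices to show that the Fourier–Jacobi expansion of $v$ is holomorphic.

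Suppose it is not, and let $\bar v$ be a leading part. We work modulo holomorphic families, so that $\bar v$ is a generalized $\lambda$-eigenvector for $T_2$. Since $U_2T_2=U_2^2$, both $U_2\bar v$ and $U_2\bar v^\natural$ are generalized $\lambda$-eigenvectors for $U_2$.

Write $h=P(U_2)v^\natural$, where $P$ is a polynomial whose reduction does not vanish at $\lambda$. By Proposition 6.1.1, $P(U_2)\bar v^\natural$ is holomorphic, and hence so is $U_2\bar v^\natural$. By §3.1, this family is the first component of a holomorphic family of weight $(k,2)$. As $U_2$ depends only on first components, $U_2^2\bar v$ is holomorphic. Therefore $U_2\bar v$ is holomorphic.

The polar parts killed by $U_2$ form a $T_2$-stable space, on which $T_2=T^J$. Proposition 3.3.1 now shows that $\bar v$ is holomorphic, a contradiction.

For an eigenform over $\mathcal O$, apply this to each finite quotient of $\mathcal O$. The resulting forms are compatible, since $f'$ and $v$ are uniquely determined by $f$. As $X$ is proper, they define an element of $S_{k,2}(\mathcal O)$. ∎

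**Remark 6.3.1.** For an arbitrary level $K$, we define forms of level $K$ as the $K$-invariant forms of a small normal level. By uniqueness, $f'$ and $v$ are $K$-invariant if $f$ is. So Theorems 1 and 2 hold at every level prime to $p$.

*Proof of Theorem 3.* The given eigenform yields an ordinary $p$-adic eigenform $f\in\mathcal K_E$ of level $K$ belonging to $\mathfrak m$.

Suppose that $\bar\rho|_{G_p}$ contains an unramified plane. Since $\chi^{1-k}$ is ramified modulo $p$, this plane is the second step of the filtration (1). Self-duality then gives (U). The form provided by Theorem 2 is ordinary, because $U_1U_2$ acts invertibly on the span of $f$ and $f'$.

The converse is a doubling argument, as in [CG] and [BCGP1]. Suppose that $S_{k,2}(E)[\mathfrak m]$ contains an ordinary form. By (4), its image under $v\mapsto U_2v^\natural$ is stable under $T_+$ and $U_2$. So the image contains a non-zero $h$ with $T_+h=ch$ and $U_2h=\lambda h$, where $\lambda\ne0$. Applying $U_1$ to the first equation gives

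$$(U_1^2-cU_1+\lambda)h=0.$$

By Corollary 3.2.2(2), $h$ is not an eigenvector for $U_1$. So each root of $x^2-cx+\lambda$ is the $U_1$-eigenvalue of an ordinary $p$-adic eigenform belonging to $\mathfrak m$. By (G3), the roots are $\bar\alpha$ and $\bar\beta$, and both $\chi^{1-k}\mathrm{ur}(\bar\alpha)$ and $\chi^{1-k}\mathrm{ur}(\bar\beta)$ are quotients of $\bar\rho|_{G_p}$. By self-duality, $\bar\rho|_{G_p}$ contains $\mathrm{ur}(\bar z/\bar\alpha)\oplus\mathrm{ur}(\bar z/\bar\beta)$. ∎
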